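# Automorphisms of prime order of affine space without rational fixed points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using twists by torsors, we construct for every prime $p$ an automorphism of order $p$ of some affine space over $\mathbb Q$ that fixes no rational point. This answers a question of Serre in the negative. As an application, we determine which finite groups can act freely on the $\ell$-adic points of an affine space.

**Introduction.** A finite $p$-group acting on an affine space in characteristic different from $p$ has a fixed point over the algebraic closure. Serre asked whether it must have one over the base field. We show that it need not, already for the field $\mathbb Q$ and the group of order $2$.

Two steps of our proof resemble the view of loop algebras taken by Pianzola [Pzl]. Twisting by an automorphism of finite order gives a torsor over the punctured line, and this torsor can become trivial inside a connected group of automorphisms. When the connected group does not preserve a fixed locus, the twist changes the arithmetic of that locus and leaves the ambient variety unchanged. We use a similar trivialization once for a torus, and once for $\mathrm{GL}_n$ in order to produce equivariant morphisms. An algebraic form of surgery then carries the phenomenon over to affine space.

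The question and the known results are recalled in **1** and **2**. General results on surgery occupy **3** through **8**. The two twisting arguments are in **9** and **10**. We construct the fixed locus in **11** through **13**, and prove the main results in **14** and **15**.

**0. Conventions and notation.** A *variety* is a smooth affine $\mathbb Q$-scheme of finite type, possibly disconnected. We fix primes $p$ and $\ell$ and put $G=\mathbb Z/p\mathbb Z$.

Our equivariant constructions involve only finite group schemes and $\mathrm{GL}_n$, which are linearly reductive. Thus fixed loci are smooth, and equivariant maps to a representation extend from closed invariant subschemes. Equivariant vector bundles are summands of the trivial bundles given by representations, and torsors under them have equivariant sections.

Write $X\sim X'$ if $X$ and $X'$ carry vector bundles with isomorphic total spaces. By [Lnd], a vector bundle on such a total space comes from the base, so $\sim$ is an equivalence relation. By the Quillen–Suslin theorem, $X\sim\mathrm{pt}$ if and only if some $X\times\mathbb A^m$ is an affine space.

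We work in the $\mathbb A^1$-homotopy category [MV] and its stabilization $\mathrm{SH}=\mathrm{SH}(\mathbb Q)$. Put $S^V=V/(V\smallsetminus0)$ and $\mathbb T^c=S^{\mathbb A^c}$. We write $\mathrm{cof}$ for homotopy cofibres, and set
$$\widetilde X=\mathrm{cof}(X\to\mathrm{pt}).$$
If $X$ is pointed, then $\widetilde X\simeq X[1]$. The quadric $Q_c=\{\sum_{i=1}^c x_iy_i=1\}$ satisfies $Q_{c+}\simeq\mathbf 1\oplus\mathbb T^c[-1]$ in $\mathrm{SH}$.

An object of $\mathrm{SH}$ has two *realizations*: its motive $\mathrm M$, and the singular chain complex of its real realization. A map is an *$N$-equivalence* if both of its realizations become isomorphisms after inverting $N$. A variety $X$ is *$N$-acyclic* if $X_+\to\mathbf 1$ is an $N$-equivalence. By compactness, both realizations of $\widetilde X$ are then killed by a power of $N$.

Besides the purity and localization theorems of [MV], we use the following facts.

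(A) A stable map $A\to B$ of pointed spaces, with $A$ compact, is represented by a map $A\wedge\mathbb T^c\to B\wedge\mathbb T^c$ for large $c$. Two representatives agree after increasing $c$ [Vvd].

(B) A compact object of $\mathrm{SH}$ whose two realizations vanish is zero ([Bch], Conservativity Theorem II).

(C) A finite étale map $\pi:X\to X'$ has a transfer $\tau:X'_+\to X_+$. Transfers are compatible with base change and products, and realize to the usual ones (see [Hys]). If $X'=\mathrm{pt}$, the element $\chi(X)=\pi\tau\in\mathrm{End}(\mathbf 1)$ realizes to $\deg X$ and to $|X(\mathbb R)|$.

**1. Serre's question.** Let a finite $p$-group act on the variety $\mathbb A^n_k$, where $k$ is a field of characteristic different from $p$. Is there a fixed point in $k^n$? This is asked in [Srr] §1 and is Question 5.1 of [EN]. The earlier results are all on the affirmative side.

**Theorem 2.** *In the above situation the following hold.*

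(i) *There is a rational fixed point if $k$ is finite, algebraically closed or equal to $\mathbb R$, or if $n\le2$.*

(ii) *There is one if $k$ is a henselian discretely valued field of characteristic $0$, provided that the residue field is algebraically closed of characteristic $\ne p$, or is finite of cardinality $\equiv1\bmod p$.*

(iii) *If $k$ has characteristic $0$, the fixed locus has a zero-cycle of degree one.*

*Proof.* For (i) see [Srr] and [EN] §5. Part (ii) is due to Esnault and Nicaise [EN], and part (iii) to Haution [Htn]. ∎

We shall see that the congruence in (ii) is optimal for every field $\mathbb Q_\ell$. Our main tool is a variant of the affine modifications of [KZ]. Related deformation spaces were used by Asanuma [Asn] to obtain stable isomorphisms, and in [ADØ] as models of suspensions.

**3. Surgery.** A *presentation* of a morphism $C\to Z$ identifies $C$, over $Z$, with the zero scheme of a map $h:Z\times W\to\mathbb A^r$ that is smooth along its zeros. Here $W$ is a vector space. When $Z=\mathrm{pt}$ we simply call $C$ presented.

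Suppose that $Z$ is a closed subvariety of $X$, with ideal generated by $g=(g_1,\dots,g_c)$. Extend $h$ to $X\times W$ and put
$$X'=X\langle C\to Z\rangle=\{(x,w,Y)\in X\times W\times\mathrm{Mat}_{r\times c}\;:\;h(x,w)=Yg(x)\}.$$
We call this the *surgery* of $X$ along $C\to Z$, with *centre* $Z$. If $C=Z\times F$, we speak of surgery along $Z$ with *fibre* $F$.

The equations $h-Yg$ present $X'\to X$. To see this, differentiate in $Y$ where $g\ne0$, and along $Z\times W$ where $g=0$. The latter also shows that $X'\to X$ is transversal to $Z$. The preimage of $Z$ is $C\times\mathbb A^{rc}$. Away from $Z$, the map $X'\to X\times W$ is a torsor under a stably trivial vector bundle.

Surgery along several disjoint centres means the fibre product over $X$ of the individual surgeries. In the equivariant version, $W$ and the targets of $h$ and $g$ are representations. For a vector space $V$ we write
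$$\Sigma^VC=V\langle C\to0\rangle,\qquad \Sigma^c=\Sigma^{\mathbb A^c}.$$

**Proposition 4.** *Let $C\to Z$ be a morphism of varieties, with $Z$ closed in $X$.*

(i) *Some vector bundle over $C$ has a presentation over $Z$. This also holds equivariantly. We use such a bundle to define $X\langle C\to Z\rangle$ in general.*

(ii) *If $C\neq\emptyset$, then $X\langle C\to Z\rangle$ is independent of all choices, up to $\sim$ over $X$.*

*Proof.* (i) Embed $C$ in some $Z\times W$, and let $C'$ be the total space of the normal bundle. The tangent bundle of $C'$ is the pullback of $T_Z\oplus W$. Hence $C'$ embeds in some $Z\times W'$ with trivial normal bundle, say with fibre $W''$.

Lift the trivialization to a map $h_0:Z\times W'\to W''$ vanishing on $C'$. By Nakayama's lemma its zero scheme is a disjoint union $C'\sqcup C''$. Choose an invariant function $e$ that is $0$ on $C'$ and $1$ on $C''$. With a new variable $s$, the equations $(h_0,\,e+(1-e)s)$ present $C'$.

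(ii) Changing the extension of $h$ translates $Y$. Each of the following operations multiplies $X'$ by an affine space:

- adding redundant generators to $g$;
- replacing $C$ by $C\times\mathbb A^1$;
- adding a variable $w'$ together with an equation $w'-\varphi(x,w)$.

Two bundles over $C$ that have presentations are stably isomorphic, as one sees from their tangent bundles. We are therefore reduced to two systems $h,h'$ of $r$ equations for the same subvariety $C\subset Z\times W$. Let $X',X''$ be the resulting surgeries.

Write $h'=\Lambda h+\Lambda'g$, where the matrix $\Lambda$ is invertible along $C$. For $\omega\in(\bigwedge^2\mathbb A^c)^r$, let $\kappa(\omega)$ be the matrix whose rows are the corresponding Koszul relations among the $g_i$. Consider
$$X'\times(\textstyle\bigwedge^2\mathbb A^c)^r\to X'',\qquad (x,w,Y,\omega)\mapsto(x,w,\Lambda Y+\Lambda'+\kappa(\omega)).$$
Where $\det\Lambda\ne0$, this map is a projection with fibre coordinate $\omega$. Where some $g_i\ne0$, it is again a product with an affine space, since the Koszul complex is split exact there. These open sets cover $X''$. Finitely presented locally polynomial algebras are symmetric algebras [BCW], so the map is a vector bundle. ∎

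The following identities are read off from the equations. They hold equally for several disjoint centres.

(S1) If $Z\subset X\subset A$, the surgery of $A$ along $X\langle C\to Z\rangle\to X$ is $A\langle C\to Z\rangle$. In particular $\Sigma^a\Sigma^b=\Sigma^{a+b}$.

(S2) Let $C\to Z$ be presented, and let $C'\to C$ be a morphism. Then $X\langle C'\to Z\rangle$ is the surgery of $X\langle C\to Z\rangle$ along $C'\times\mathbb A^{rc}\to C\times\mathbb A^{rc}$.

(S3) $(X\times\mathbb A^1)\langle C\to Z\times\mathbb A^1\rangle=X\langle C\to Z\rangle$.

(S4) If $X$ is presented by $b$ equations, then $\Sigma^c(X\langle C\to Z\rangle)$ is the surgery of $\Sigma^cX$ along $C\times\mathbb A^{bc}\to Z\times\mathbb A^{bc}$.

**5. Homotopy types.** Let $\nu$ be the normal bundle of $Z$ in $X$. Since $X'\to X$ is an equivalence over $X\smallsetminus Z$, purity gives
$$\mathrm{cof}(X'\to X)\simeq\mathrm{cof}\big(\mathrm{Th}(C,\nu)\to\mathrm{Th}(Z,\nu)\big).\tag{5.1}$$
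If $\nu$ is stably trivial of rank $d$, this is $\mathrm{cof}(C\to Z)\wedge\mathbb T^d$ in $\mathrm{SH}$. Disjoint centres contribute a direct sum.

Suppose that $X=X_0\times\mathbb A^m$ and that the centres miss $X_0\times0$. Then $X_0\times 0$ lifts to $X'$, so
$$\widetilde{X'}\simeq\widetilde{X_0}\oplus\mathrm{cof}(X'\to X).\tag{5.2}$$

For presented $C$ there are *unstable* equivalences
$$\widetilde{\Sigma^VC}\simeq\widetilde C\wedge S^V,\qquad\text{and}\qquad\Sigma^VC\simeq C\wedge S^V\ \text{ if $C$ has a base point $o$}.\tag{5.3}$$
The first is (5.1). For the second, embed $C\times V$ in $\Sigma^VC$ by $Y=0$. The union of $o\times V$ and $\{g\ne0\}$ is contractible; collapse it and apply purity. If a group acts on all the data, both equivalences are zigzags of equivariant maps.

We also need a join with $U=\mathrm{GL}(V)$. For a presented variety $C=\{h=0\}\subset W$ and an integer $e\ge1$, put
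$$J=J_e(C)=\{(u,w,y)\in\mathrm{End}(V)\times W\times\mathbb A^r\;:\;h(w)=\det(u)^e\,y\}.$$
It is smooth over $\mathrm{End}(V)$, and its restriction to $U$ is $U\times W$. It contains $J^0=\{y=0\}=\mathrm{End}(V)\times C$. Over $\{\det=0\}$ this inclusion is the zero section of a vector bundle. By localization,
$$J/J^0\simeq U_+\wedge(W/C)\simeq U_+\wedge\widetilde C .$$
The map $J\to W$ induces the projection $U_+\wedge\widetilde C\to\widetilde C$ on quotients. Let $\overline U=\widetilde U[-1]$, which is a direct summand of $U_+$. Since $J^0\simeq C$ and $W$ is contractible, we obtain in $\mathrm{SH}$:
$$\text{the natural map }\widetilde J[-1]\to J/J^0\text{ is the inclusion }\overline U\wedge\widetilde C\to U_+\wedge\widetilde C.\tag{5.4}$$

We next show that maps into $\Sigma^cC$ are governed by homotopy theory. The proof follows the patching arguments of Quillen and Suslin, and their use in [CTO] and [AHW2].

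For a variety $X$ and a $\mathbb Q$-algebra $R$, let $E(R)\subset\mathrm{Aut}_R(X_R)$ consist of all specializations $e(a)$, $a\in R^m$. Here $m$ is arbitrary, and $e$ is an automorphism of $X\times\mathbb A^m$ over $\mathbb A^m$ with $e(0)=1$. Then $E$ is a group functor, and it takes surjections to surjections.

**Proposition 6.** *Let $X=\Sigma^cC$, where $C$ is presented by $r\ge1$ equations and $c\ge r+2$. Let $T$ be a variety.*

(i) *Two morphisms $T\to X$ that agree in the $\mathbb A^1$-homotopy category lie in the same orbit of $E(\mathcal O(T))$.*

(ii) *Let $T_0\subset T$ be a closed subvariety and let $o\in X(\mathbb Q)$. Every pointed homotopy class $T/T_0\to(X,o)$ is represented by a morphism $T\to X$ with constant value $o$ on $T_0$.*

*Proof.* *Step 1: patching.* Let $f\in R$ and $e(s)\in E(R_f[s])$, where $s$ is a set of variables. We claim that for large $n$ the element
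$$e(s+f^ns')\,e(s)^{-1}$$
lifts to some $\delta(s,s')\in E(R[s,s'])$ with $\delta(s,0)=1$.

It suffices to treat the universal case, where $R$ is a polynomial ring and $f$ is one of its variables. The automorphism $e(s+s')e(s)^{-1}$ and its inverse are the identity modulo $s'$. Replacing $s'$ by $f^ns'$ therefore clears their denominators. The result is a family over an affine space that is trivial at the origin, as required. The claim has two consequences.

(P1) *If $x\in X(R[s])$ lies in the orbit of $x(0)$ over every $R_{\mathfrak m}[s]$, then it does so over $R[s]$.* Indeed, the $b\in R$ with $x(s+bs')\in E(R[s,s'])\,x(s)$ form an ideal. Suppose that $x(s)=e(s)x(0)$ over $R_f[s]$. Then $\delta\,x(s)$ and $x(s+f^ns')$ agree over $R_f$ and modulo $s'$. They agree after multiplying $s'$ by a further power of $f$, so the ideal contains a power of $f$. It is thus the unit ideal.

(P2) *If $A\to B$ is flat, $f\in A$ and $A/f\cong B/f$, then $E(B_f)=E(B)\,E(A_f)$.* Indeed, write a given element as $e_0(b/f^m)$, and apply the claim to $e(s)=e_0(s/f^m)$. Choose $b=a+f^nb'$ with $a$ defined over $A$. Then $e(b)=\delta(a,b')e(a)$.

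*Step 2: polynomial rings.* Write $X=\{h(w)=Yg\}$, and let $Y_i$ be the columns of $Y$. The following moves belong to $E$:

1. $g\mapsto\gamma g$ and $Y\mapsto Y\gamma^{-1}$, for an elementary matrix $\gamma$;
2. $w\mapsto w+g_j\xi$ and $Y_j\mapsto Y_j+(h(w+g_j\xi)-h(w))/g_j$;
3. $Y_i\mapsto Y_i+g_j\eta$ and $Y_j\mapsto Y_j-g_i\eta$, for $i\neq j$;
4. $g\mapsto g+a\,v(Y)$, where $v(Y)\in\ker Y$ is the vector of signed maximal minors of the first $r+1$ columns.

If some $g_j$ is a unit, moves 1, 2 and 3 lead to the unique point $x_0$ with $g=(1,0,\dots,0)$, $w=0$ and $Y_i=0$ for $i>1$.

Over a field we can always make some $g_j$ nonzero. Indeed, if $g=0$ then $dh$ is surjective at $w$. Move 2 then changes $Y$ arbitrarily, and move 4 makes $g\ne0$. Lifting the parameters from the residue fields, we see that the moves act transitively over every semilocal ring. So far we have used only $c\ge r+1$.

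Now let $R$ be local, and let $x\in X(R[s])$ have $g_c$ monic. The ring $R[s]/(g_c)$ is semilocal or zero. Apply the preceding paragraph to $\Sigma^{c-1}C$ over this ring, and lift the moves. We obtain $g_1\equiv1\bmod g_c$, and then $g_1=1$. So $x$ is in the orbit of $x_0$.

Over $K[s_1,\dots,s_n]$, with $K$ a field, constant moves make $g_c\ne0$. A change of variables makes it monic in $s_n$, up to a scalar. By (P1) and induction on $n$, there is a single orbit.

*Step 3: smooth rings.* We use [CTO] Théorème 1.1 (compare [AHW3] Proposition 2.2). It concerns a functor $\mathbf F$ from algebras over an infinite field to pointed sets, with three properties:

- it commutes with filtered colimits;
- $\mathbf F(K[s_1,\dots,s_n])\to\mathbf F(K(s_1,\dots,s_n))$ has trivial kernel for all fields $K$;
- for $A\to B$ as in (P2), the kernel of $\mathbf F(A)\to\mathbf F(A_f)$ surjects onto that of $\mathbf F(B)\to\mathbf F(B_f)$.

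Its conclusion is that $\mathbf F(R[s])\to\mathbf F(\mathrm{Frac}(R)(s))$ has trivial kernel for every local ring $R$ of a smooth variety.

Take $\mathbf F(R)=E(R)\backslash X(R)$, pointed by $x_0$. The first property is clear, and the second is Step 2. For the third, let $x\in X(B)$ equal $e_1e_2x_0$ over $B_f$, with $e_1\in E(B)$ and $e_2\in E(A_f)$. Then $e_1^{-1}x$ and $e_2x_0$ glue to a point of $X(A)$.

Together with (P1), this shows that for smooth $R$ every $x\in X(R[s_1,\dots,s_n])$ is in the orbit of $x(0)$.

*Step 4: excision.* For smooth $R$, put $X_\bullet(R)=X(R[\Delta^\bullet])$ and $E_\bullet(R)=E(R[\Delta^\bullet])$. The simplicial group $E_\bullet(R)$ is connected. By Step 3, the components of $X_\bullet(R)$ are the orbits of its vertices. Recall that an equivariant map between homogeneous spaces of a simplicial group is a Kan fibration.

Let $A\to B$ be étale, with $A$ smooth and $A/f\cong B/f$. We claim that the fibre product
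$$X_\bullet(A)=X_\bullet(B)\times_{X_\bullet(B_f)}X_\bullet(A_f)$$
is a homotopy fibre product. Fix vertices $x_1$ of $X_\bullet(B)$ and $x_2$ of $X_\bullet(A_f)$ that map to the same component $O$ of $X_\bullet(B_f)$. By (P2), the map $(a,b)\mapsto a^{-1}b$ from $E_\bullet(B)\times E_\bullet(A_f)$ to $E_\bullet(B_f)$ is a surjective orbit map. Hence $(a,b)\mapsto a^{-1}bx_2$ is a Kan fibration onto $O$.

Its fibre and its homotopy fibre over $x_1$ are the strict and the homotopy fibre products of
$$E_\bullet(B)\to O\leftarrow E_\bullet(A_f).$$
These are therefore equivalent. Dividing by the free action of the stabilizers of $x_1$ and $x_2$ proves the claim.

By [AHW2] Proposition 2.1.3, this excision property implies that $X_\bullet(\mathcal O(T))$ is the space of maps from $T$ to $X$ in $\mathbb A^1$-homotopy theory. This gives (i). Restriction to $T_0$ is surjective on $E_\bullet$, so it is a Kan fibration on $X_\bullet$. Its fibre over $o$ is thus the space of pointed maps $T/T_0\to X$, which gives (ii). ∎

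**7. The torsion of a morphism.** To recognize affine spaces we use an analogue of Whitehead torsion. An *arrow* is a morphism of nonempty connected varieties. Consider finite formal sums
$$s=\sum\mathbb L^{j_i}\alpha_i,$$
where the $\alpha_i$ are arrows and $j_i\in\mathbb Z$. Choose $j$ with all $j+j_i\ge0$. Embed the targets of the arrows $\alpha_i\times\mathbb A^{j+j_i}$ disjointly in an affine space $A$, and let $\mathrm K(s)$ be the surgery of $A$ along these arrows. Call $s$ *negligible* if $\Sigma^c\mathrm K(s)\sim\mathrm{pt}$ for some $c$, and hence for all large $c$.

This does not depend on the choices. Increasing $j$ multiplies $\mathrm K(s)$ by an affine space. By (S4), applying $\Sigma^c$ amounts to replacing $A$ by $A\times\mathbb A^c$. Finally, two closed embeddings of a variety in affine spaces differ by an automorphism once enough coordinates have been added.

Declare $s$ and $s'$ equivalent if, for every $t$, the sum $s+t$ is negligible exactly when $s'+t$ is. The classes $[s]$ form a commutative monoid $\mathcal M$, and $\mathbb L$ is an automorphism of it. Replacing the source of an arrow by a vector bundle over it does not change its class. We have the following rules.

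(a) $[s]=0$ if and only if $s$ is negligible. In particular, vector bundle projections have class $0$.

(b) If $X'$ is the surgery of a connected variety $X$ along arrows $\alpha_i$ with disjoint centres of positive codimension, then $[X'\to X]=\sum[\alpha_i]$.

(c) $[C\to Z\times\mathbb A^1]=\mathbb L\,[C\to Z]$.

(d) Let $\alpha:C\to Z$ be presented, with $[\alpha]$ invertible in $\mathcal M$. Then for every arrow $\beta:C'\to C$,
$$[\alpha\beta]=[\alpha]+\mathbb L^{\dim Z-\dim C}[\beta].$$

Rules (b) and (c) follow from (S1) and (S3). For the other two, let $s$ be negligible. By (S4), a surgery of $\mathrm K(s)$ along a sum $t$ becomes a surgery of an affine space along some $\mathbb L^mt$, once we apply $\Sigma^c$ and multiply by an affine space. Some suspension of it is therefore $\sim\mathrm{pt}$ if and only if $t$ is negligible.

Let $m$ now be the relative dimension of $\mathrm K(s)\to A$. Up to a product with an affine space, $\mathrm K(s+t)$ is the surgery of $\mathrm K(s)$ along $\mathbb L^mt$. This proves (a), the converse being the case $t=0$.

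For (d), take a negligible sum $s=\alpha+s'$. By (S2), $\mathrm K(\alpha\beta+s'+t)$ is in the same way the surgery of $\mathrm K(s)$ along $\mathbb L^m(\mathbb L^{\dim Z-\dim C}\beta+t)$. Hence $[\alpha\beta]+[s']=\mathbb L^{\dim Z-\dim C}[\beta]$. Adding $[\alpha]$ gives (d).

**Proposition 8.** *Let $P$ be a presented $\mathbb A^1$-contractible variety of dimension $D$, with a rational point $o$. For a variety $M$ put*
$$\{M\}=[M\times P\to M],$$
*summing over the components of $M$. Then the following hold.*

(i) *$[M\times o\to M\times P]+\mathbb L^D\{M\}=0$. In particular, $\{M\}$ is invertible.*

(ii) *If $M_0\subset M$ is a smooth principal divisor, then $\{M\}=\{M_0\}+\{M\smallsetminus M_0\}$.*

(iii) *Let $g:M\to\mathbb A^c$ be such that each $(g_1,\dots,g_i)$ is smooth along its zeros. Let $M_0=g^{-1}(0)$, and let $\Omega\subset M\times\mathbb A^c$ be given by $\sum y_ig_i=1$. Then*
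$$\{\Omega\}=\mathbb L^{c-1}(\{M\}-\{M_0\}).$$

*Proof.* We may assume that $M$ is connected.

(i) Let $X=\Sigma^cP$ with $c$ large. By (5.3) and Proposition 6(i), any two morphisms from a given variety to $X$ lie in one $E$-orbit. Elements of $E$ extend to an ambient affine space. Comparing the identity with a constant map, we see that $X$ is a retract of an affine space. Its vector bundles are therefore trivial.

Let $m$ be the relative dimension of $X\to\mathbb A^c$. The fibre over $0$ is $P\times\mathbb A^{m-D}$, and the fibre over a rational point $v\ne0$ is $\mathbb A^m$. Let $X'$ be the surgery of $X$ along
$$o\times\mathbb A^{m-D}\to P\times\mathbb A^{m-D}\qquad\text{and}\qquad P\times\mathbb A^m\to\mathbb A^m.$$
By (b), it suffices to prove that $[M\times X'\to M\times X]=0$.

By (S2), the first surgery turns $X$ into $\mathbb A^c\langle o\to0\rangle$, which is $\sim\mathbb A^c$ over $\mathbb A^c$. Hence $X'\sim\mathbb A^c\langle P\to v\rangle\cong X$. Some vector bundle over $X'$ is thus isomorphic to $X\times\mathbb A^a$, and we may replace $X'\to X$ by a morphism $\gamma:X\times\mathbb A^a\to X$.

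Write $\gamma=e\cdot\mathrm{pr}$ with $e\in E(\mathcal O(X\times\mathbb A^a))$. Choose a closed embedding $\iota:X\times\mathbb A^a\to\mathbb A^j$ and extend $e$ to $\mathbb A^j$. The resulting automorphism of $X\times\mathbb A^j$ carries the arrow $(\mathrm{pr},\iota)$ to $(\gamma,\iota)$. By (c), we get $[M\times\gamma]=[M\times\mathrm{pr}]=0$.

(ii) Let $M_0$ be defined by $\delta$, and let $P=\{h=0\}\subset W$. Identify $M\smallsetminus M_0$ with the hypersurface $\delta z=1$ in $M\times\mathbb A^1$. Surgery along it with fibre $P$ gives
$$X=\{h(w)=Y(\delta z-1)\}.$$
By (b) and (c), $\{M\smallsetminus M_0\}=\mathbb L[X\to M]$.

Put $P_1=\Sigma^1P=\{h(w)=Yg\}$. The same rules give $[M\times P_1\to M]=\mathbb L^{-1}\{M\}$, which is invertible. The fibre $g=-1$ of $P_1$ is isomorphic to $W$. The equation $g+1=z\delta$ exhibits $X$ as the surgery of $M\times P_1$ along
$$\beta:M_0\times W\to M_0\times P_1.$$
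Apply (d) to $X\to M\times P_1\to M$ and to $M_0\times W\to M_0\times P_1\to M_0$. This gives
$$[X\to M]=\mathbb L^{-1}\{M\}+\mathbb L^{-\dim P_1}[\beta],\qquad 0=\mathbb L^{-1}\{M_0\}+\mathbb L^{-\dim P_1}[\beta].$$
Part (ii) follows.

(iii) The open set $g_1\ne0$ of $\Omega$ is $(M\smallsetminus g_1^{-1}(0))\times\mathbb A^{c-1}$. Its complement is $\mathbb A^1$ times the analogous variety for $g_2,\dots,g_c$ on $g_1^{-1}(0)$. Apply (ii) and induction on $c$. ∎

**9. Twisting over the punctured line.** Keep the notation of Proposition 8. Let $\mathcal F\subset\mathcal M$ be the group generated by the classes $\mathbb L^j\{\Omega\}$, where $j\in\mathbb Z$ and $\Omega$ is a connected variety that admits a free $G$-action.

Assume that $p\nmid\ell-1$. We claim that there are spectra $\Xi,\Xi'$ of number fields, independent of $P$ and without $\mathbb Q_\ell$-points, such that
$$\{\mathrm{pt}\}+\{\Xi\}-\{\Xi'\}\in\mathcal F.\tag{9.1}$$

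First let $p$ be odd. The group $G$ cyclically permutes the coordinates of the torus $T_1=\{z_1\cdots z_p=1\}$, and it commutes with translation by the diagonal $\mu_p$. Twisting by the Kummer covering $z^p=t$ of $\mathrm{Spec}\,\mathbb Q[t,t^{-1}]$ gives the family of $G$-varieties
$$T_t=\{z_1\cdots z_p=t\}.$$
The Kummer torsor becomes trivial in the split torus $T_1$, so $T_\ell\cong T_1$ as varieties. The fixed locus of the family, however, is the Kummer covering itself.

This fixed locus is cut out by $g=(z_i-z_{i+1})_{i<p}$, an equivariant map to the representation $\mathbb Q^p/\mathbb Q$. The variety $\Omega_t$ of Proposition 8(iii), with $y$ in the dual representation, is connected and has a free $G$-action. Thus $\{T_t\}\equiv\{T_t^G\}$ modulo $\mathcal F$. Comparing $t=1$ with $t=\ell$ gives (9.1), with
$$\Xi=\mathrm{Spec}\,\mathbb Q(\zeta_p),\qquad\Xi'=\mathrm{Spec}\,\mathbb Q(\ell^{1/p}).$$
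Neither has a $\mathbb Q_\ell$-point.

Now let $p=2$, so that $\ell=2$. We replace the torus by an elliptic curve, which carries two involutions visible in the affine models
$$\Gamma_1:\ y^2=x^4+2x+2,\qquad\Gamma_0:\ v^2=u^3-8u+4.$$
In the coordinates $x$ and $u=2(y+x^2)$, the curve $\Gamma_1$ reads $ux^2+2x+2=u^2/4$. The substitution $v=2ux+2$ identifies the open sets $u\ne0$ of the two curves. The divisor $u=0$ consists of one reduced rational point on $\Gamma_1$, and of two on $\Gamma_0$. Hence $\{\Gamma_0\}=\{\Gamma_1\}+\{\mathrm{pt}\}$.

The involutions $y\mapsto-y$ and $v\mapsto-v$ are free away from
$$\Xi=\{x^4+2x+2=0\},\qquad\Xi'=\{u^3-8u+4=0\}.$$
This proves (9.1). Both polynomials are irreducible over $\mathbb Q_2$, since their roots have valuations $1/4$ and $2/3$.

Our second use of twisting kills homology without changing a fixed locus. It plays the role of the free equivariant cells in the work of Jones [Jns] and Oliver [Olv].

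**Proposition 10.** *Let $V$ have dimension $n\ge2$, and put $U=\mathrm{GL}(V)$. Let $H\subset\mathrm{SL}(V)$ be a finite subgroup scheme, and let $\mu\subset H$ be a central subgroup with $V^\mu=0$. Suppose given varieties $C,X_1,\dots,X_b$, integers $m_i\geq1$, and a stable map*
$$\epsilon:\widetilde C\to\bigoplus_i\widetilde{X_i}\wedge Q_{nm_i+}.$$
*Then there is an $H$-variety $\Phi$ with the following properties.*

(i) *$\Phi^\mu$ is an iterated equivariant vector bundle over $C$, where $H$ acts trivially on $C$.*

(ii) *$\widetilde\Phi\simeq\mathrm{cof}(\chi(H)\,\epsilon)\wedge\overline U\wedge\mathbb T^j$ for some $j$.*

*Proof.* By Proposition 4(i), we may assume that $C$ and the $X_i$ are presented.

*Step 1: the target.* Consider the representation
$$A=\bigoplus_i\big(V^{m_i}\oplus (V^*)^{m_i}\big)\oplus\mathbb Q^{n-1}$$
of $U$. Let $q_i$ be the pairing on the $i$-th summand. Let $\Delta_i\subset A$ be the locus where $q_i=1$ and the last component is $(i,0,\dots,0)$. The $\Delta_i$ are disjoint, of codimension $n$, defined by invariant equations, and disjoint from $A^\mu$.

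Let $Z_0$ be the surgery of $A$ along the $\Delta_i$ with fibres $J_1(X_i)$, where $U$ acts trivially on these fibres. It is presented by invariant equations. Any rational point $o$ over $0\in A$ is fixed by $U$, and we take it as base point. By (5.1) and (5.4),
$$Z_0\simeq\overline U\wedge\Big(\bigoplus_i\widetilde{X_i}\wedge Q_{nm_i+}\Big)\wedge\mathbb T^n .$$
Put $\Pi=\widetilde C\wedge S^V$, a pointed $U$-space. The retraction $U_+\to\overline U$ and the map $\epsilon$ define a stable map $\psi:U_+\wedge\Pi\to Z_0$.

*Step 2: twisting.* Let $\pi:U\to H\backslash U$ be the natural $H$-torsor, with transfer $\tau$. By base change, $\tau\pi$ is the transfer $U_+\to(H\times U)_+$ followed by multiplication. The inclusion $H\to\mathrm{SL}(V)$ is a product of elementary matrices, because $\mathcal O(H)$ is a product of fields. So multiplication is homotopic to the projection, and $\tau\pi=\chi(H)$.

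The $H$-actions on $\Pi$ and $Z_0$ extend to $U$, so their twists by $\pi$ are trivial. Concretely, the formula
$$\varphi^\sharp(u,x)=u\,\varphi(u,u^{-1}x)$$
defines an $\mathrm{End}(\mathbf 1)$-linear bijection on the stable maps $U_+\wedge\Pi\to Z_0$. It commutes with smashing with the identity of $S^{V^m}$.

Choose $\psi_0$ with $\psi_0^\sharp=\psi$, and put
$$\theta=\psi_0\circ(\tau\wedge1):(H\backslash U)_+\wedge\Pi\to Z_0.$$
Then $(\theta\circ(\pi\wedge1))^\sharp=\chi(H)\psi$.

For large $m$, let $Z=\Sigma^{V^m}Z_0$ and $C_1=\Sigma^{V^{m+1}}C$. The variety $C_1$ is presented by invariant equations $h_1$ in a representation $W_1$ of $U$. By (5.3) we have, compatibly with the actions,
$$W_1/C_1\simeq\Pi\wedge S^{V^m},\qquad Z\simeq Z_0\wedge S^{V^m}.$$
By (A) and Proposition 6(ii), the class $\theta\wedge S^{V^m}$ is represented by a morphism $\theta:(H\backslash U)\times W_1\to Z$ with value $o$ on $(H\backslash U)\times C_1$. Define
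$$\phi:U\times W_1\to Z,\qquad\phi(u,w)=u\,\theta(Hu,u^{-1}w).$$
Then $\phi(\gamma u,\gamma w)=\gamma\,\phi(u,w)$ for $\gamma\in H$. Moreover $\phi$ has value $o$ on $U\times C_1$, and it represents $\chi(H)\psi\wedge S^{V^m}$.

*Step 3: clearing denominators.* Choose coordinates on $Z$ that vanish at $o$. Their pullbacks under $\phi$ lie in the ideal of $\mathcal O(U\times W_1)$ generated by $h_1$. On $J=J_e(C_1)$ we have $h_1=\det(u)^ey$. For large $e$, therefore, $\phi$ extends to a morphism $\phi:J\to Z$ with value $o$ on $J^0$. It is equivariant for the action $\gamma(u,w,y)=(\gamma u,\gamma w,y)$ of $H$. By (5.4),
$$\mathrm{cof}(\phi)\simeq\mathrm{cof}(\chi(H)\epsilon)\wedge\overline U\wedge\mathbb T^{n(m+1)}.$$
Note also that $J^\mu=C\times\mathbb A^r$ for some $r$, with trivial action.

*Step 4: surgery.* The centres $\Delta_i$ miss $A^\mu$, so $Z^\mu$ is an iterated equivariant vector bundle over $A^\mu$. It is thus an affine space, and an $H$-equivariant retract of a representation. Hence there is an equivariant retraction $Z\to Z^\mu$.

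The ideal of $Z^\mu$ is spanned by the nontrivial $\mu$-isotypic part of $\mathcal O(Z)$ and by products of its elements. Finitely many of these elements, together with the retraction, give an equivariant closed embedding
$$Z\subset A'=Z^\mu\times V',$$
where $V'$ is a representation of $H$ with $V'^\mu=0$. In particular $A'^\mu=Z^\mu$.

Let $\Phi$ be the equivariant surgery of $A'$ along $\phi:J\to Z$. Its $\mu$-fixed locus lies over $Z$, and so it is an iterated vector bundle over $J^\mu$. This proves (i). The normal bundle of $Z$ in $A'$ is stably trivial, so (ii) follows from (5.1). ∎

The maps $\epsilon$ will come from a relation between permutation modules. Call a prime $q\neq\ell$ *admissible* if $q\equiv1\bmod6$ and $\ell$ is neither a square nor a cube modulo $q$. There are infinitely many such primes, by Chebotarev's theorem applied to $\mathbb Q(\zeta_3,\ell^{1/6})$.

For admissible $q$, let $K=\mathrm{Spec}\,\mathbb Q(\ell^{1/q})$. Let $K_2,K_3$ be the spectra of the quadratic and cubic subfields of $\mathbb Q(\zeta_q)$. Put
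$$S_q=K\sqcup(K_2\times K)\sqcup K_3,\qquad S'_q=K_2\sqcup(K_3\times K).$$
Neither scheme has a $\mathbb Q_\ell$-point.

**Proposition 11.** *Let $a:S_{q+}\to\mathbf 1$ be the structure map. There is a stable map $b:S_{q+}\to S'_{q+}$ such that $(a,b):S_{q+}\to\mathbf 1\oplus S'_{q+}$ is a $q$-equivalence.*

*Proof.* Identify the motives of finite schemes with permutation modules. Projections and transfers realize all homomorphisms between these modules.

Over $R=\mathbb Z[1/q]$ we have $\mathrm M(K)=R\oplus\rho$, with $\rho\cong R[\zeta_q]$. The Galois group $\mathbb F_q\rtimes\mathbb F_q^\times$ acts on $\rho$ through multiplication by roots of unity and through the Galois action. The module $\mathrm M(K_d)\otimes\rho$ is a free $R[\zeta_q]$-module of rank $d$ with a semilinear action of $\mathbb F_q^\times$. Since $R[\zeta_q]/R$ is Galois and $R$ is principal, descent gives $\mathrm M(K_d)\otimes\rho\cong\rho^d$. Hence there is an isomorphism
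$$\rho\oplus(\mathrm M(K_2)\otimes\rho)\cong\mathrm M(K_3)\otimes\rho.$$
Extend it by zero, multiply it by a power of $q$, and lift it to a stable map $b_0:K_+\oplus(K_2\times K)_+\to(K_3\times K)_+$.

Let $\pi:K\to\mathrm{pt}$ be the structure map, and put $e=\chi(K)-\tau\pi\in\mathrm{End}(K_+)$. Its motive is $q$ times the projector onto $\rho$. Its real realization is zero, because $K(\mathbb R)$ is a single point. We let $e$ act on each $(K_d\times K)_+$ through the second factor.

Let $b$ be the sum of $eb_0e$, the projection $(K_2\times K)_+\to K_{2+}$, and the transfer $K_{3+}\to(K_3\times K)_+$. After inverting $q$, both realizations of $(a,b)$ identify the summands $\mathbf 1$, $K_{2+}$ and $K_{3+}$ on the two sides. Nothing else remains in the real realization. On the remaining motives, $eb_0e$ is an isomorphism. ∎

The local obstruction in the next result is of the kind used by Colliot-Thélène and Coray [CTC] to construct conic bundles with a zero-cycle of degree one and no rational point.

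**Proposition 12.** *Let $n$ be an odd prime, $q$ an admissible prime, and $\Xi_0$ a finite variety without $\mathbb Q_\ell$-points. There is an $nq$-acyclic variety $F$ with $F(\mathbb Q_\ell)=\emptyset$ and $F(\Xi_0)\ne\emptyset$.*

*Proof.* Put $N=nq$.

*Step 1: the fibre.* Let $H\subset\mathrm{SL}_n$ be the Heisenberg group scheme. It is generated by the scalars $\mu=\mu_n$, the matrices $\mathrm{diag}(1,\zeta,\dots,\zeta^{n-1})$ with $\zeta\in\mu_n$, and the cyclic permutation matrix. It has order $n^3$. Moreover $H/\mu=\mu_n\times\mathbb Z/n$ and $H(\mathbb R)=\mathbb Z/n$. Put
$$S=S_q\sqcup S_q'\sqcup\Xi_0,\qquad S'=S_q'\sqcup S_q'\sqcup\Xi_0.$$
By Proposition 11, the map $b\oplus\mathrm{id}$ induces a $q$-equivalence $\widetilde S\to S'_+[1]$.

Embed $S'$ in $S\times(\mathbb A^n\smallsetminus0)$. Let $C$ be the surgery of $S\times\mathbb A^n$ along $S'$ with empty fibre, presented by $h=1$. By (5.2),
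$$\widetilde C\simeq\widetilde S\oplus(S'_+\wedge\mathbb T^n).$$
For $X_1=\mathrm{pt}\sqcup S'$ we have $\widetilde{X_1}\simeq S'_+[1]$. We thus obtain a $q$-equivalence $\epsilon:\widetilde C\to\widetilde{X_1}\wedge Q_{n+}$. The element $\chi(H)$ realizes to $n^3$ and $n$. So Proposition 10 gives an $N$-acyclic $H$-variety $\Phi$ such that $\Phi^\mu$ is an iterated vector bundle over $C$.

*Step 2: the base.* Choose $f_0\in\mathbb Q[x]$ with a root in each residue field of $S$ and no root in $\mathbb Q_\ell$. The valuation of $f_0$ is bounded above on $\mathbb Q_\ell$. For a suitable large $m$, the polynomial
$$f=1+\ell\,(\ell^{-m}f_0)^n$$
is separable and satisfies
$$v_\ell(f(x))\equiv1\pmod n\qquad\text{for all }x\in\mathbb Q_\ell.\tag{12.1}$$

Let $\Gamma$ be the curve $w^n=f(x)$. Let $B$ be its surgery along $\{w=0\}$ with fibre $\mu_n$, namely
$$B=\{w^n=f(x),\ \ y^n-1=zw\}.$$
The group $\mu_n$ acts freely on $B$, with weights $1,1,-1$ on $w,y,z$. A root of $f_0$, together with $(w,y,z)=(1,1,0)$, gives a morphism $S\to B$.

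Let $L/\mathbb Q$ be a cyclic extension of degree $n$ in which $\ell$ is inert. Then $H/\mu$ acts freely on $\Theta=B\times\mathrm{Spec}\,L$. Let $\Theta_0\to S$ be the $H$-torsor induced from the $\mathbb Z/n$-torsor $S\times\mathrm{Spec}\,L$. The morphism $S\to B$ extends to an $H$-equivariant morphism $\Theta_0\to\Theta$.

*Step 3: the variety.* Let $F^\sharp$ be the equivariant surgery of $\Theta\times\Phi$ along
$$\Theta_0\times_S\Phi^\mu\to\Theta\times\Phi^\mu.\tag{12.2}$$
All stabilizers on $\Theta\times\Phi$ lie in $\mu$, which has prime order. So $H$ acts freely away from the centre. The preimage of the centre maps equivariantly to $\Theta_0$, so $H$ acts freely there too. Put $F=F^\sharp/H$.

The map $C\to S$ has a section. Combined with zero sections, it gives an equivariant map $\Theta_0\to F^\sharp$. Hence $F(S)\ne\emptyset$, and in particular $F(\Xi_0)\neq\emptyset$.

Suppose that $F$ has a $\mathbb Q_\ell$-point, with coordinate $x$. Its fibre in $F^\sharp$ is an $H$-torsor lifting the $(\mu_n\times\mathbb Z/n)$-torsor given by $f(x)$ and $L$. Under $H/\mu\subset\mathrm{PGL}_n$, the latter torsor defines the cyclic algebra $(L\otimes\mathbb Q_\ell,f(x))$. Since $H\subset\mathrm{GL}_n$, this algebra is split. But $f(x)$ is not a norm from the unramified extension of degree $n$, by (12.1). Hence $F(\mathbb Q_\ell)=\emptyset$.

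*Step 4: acyclicity.* We invert $N$ in all coefficients. On the motive of an $H$-variety $X$, the correspondence $H\times X\to X\times X$, divided by $n^3$, is a natural projector. Denote its image by $\mathrm M(X)^H$. If $X/H$ is smooth, the quotient map and its transposed graph identify $\mathrm M(X)^H$ with $\mathrm M(X/H)$.

The projector is compatible with the Gysin sequences of the centre of a surgery and of its preimage. So a surgery preserves $\mathrm M(-)^H$ whenever the morphism along which it is performed does. The same statements hold for $\mu_n$.

Applied to $B\to\Gamma$, this gives
$$\mathrm M(\Theta)^H=\mathrm M(B/\mu_n)=\mathrm M(\Gamma/\mu_n)=\mathrm M(\mathbb A^1)=\mathbf 1.$$
Up to vector bundles, (12.2) is the map $\Theta_0\times_SC\to\Theta\times C$. On quotients this is a section of the projection $(B/\mu_n)\times C\to C$, so it induces an isomorphism of motives. Therefore
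$$\mathrm M(F)=\mathrm M(\Theta\times\Phi)^H=\mathrm M(\Theta)^H=\mathbf 1.$$

Since $n$ is odd, $(x,z)$ is a homeomorphism $B(\mathbb R)\cong\mathbb R^2$, the field $L$ is totally real, and all $H$-torsors over $\mathbb R$ are trivial. Thus
$$\Theta(\mathbb R)\cong\mathbb R^2\times H(\mathbb R),\qquad\Theta_0(\mathbb R)\cong S(\mathbb R)\times H(\mathbb R).$$
It follows that (12.2) is a homotopy equivalence on real points. By (5.1), $F^\sharp(\mathbb R)$ consists of $n$ components, each $\mathbb Z[1/N]$-acyclic, permuted simply transitively by $H(\mathbb R)$. So $F(\mathbb R)=F^\sharp(\mathbb R)/H(\mathbb R)$ is $\mathbb Z[1/N]$-acyclic. ∎

From now on $V=\mathbb Q(\zeta_p)^2$ and $\nu=\dim V$. Thus $G\subset\mathrm{SL}(V)$ and $V^G=0$.

**Proposition 13.** *Let $\Xi_0$ be a finite variety without $\mathbb Q_\ell$-points. There is a presented $\mathbb A^1$-contractible variety $P$, with a rational point and an action of $G$, such that $P^G(\mathbb Q_\ell)=\emptyset$ and $P^G(\Xi_0)\ne\emptyset$.*

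*Proof.* Choose an odd prime $n$ and admissible primes $q,q'$, with $p,n,q,q'$ distinct. Put $N=nq$, $S=S_{q'}$ and $S'=S'_{q'}$. Proposition 12 gives an $N$-acyclic variety $F$ with $F(\mathbb Q_\ell)=\emptyset$ that receives a morphism from $\Xi_0\sqcup S\sqcup S'$. Being acyclic, $F$ is connected.

Put $x=\widetilde F$. Its realizations are killed by a power of $N$, so $p$ and $q'$ act invertibly on them.

The variety $\Sigma^1F$ has a rational point $o$. Let $F^-$ be the surgery of an affine space along $o\to\Sigma^1F$. By (5.1) and (5.3),
$$\widetilde{F^-}\simeq x\wedge\mathbb T^j[-1].$$
Enlarging the affine space, we may take $j$ to be a positive multiple of $\nu$.

Choose $m\ge1$ such that $\nu$ divides $d=\dim F+m$. Embed $S\sqcup S'$ in $F\times(\mathbb A^m\smallsetminus0)$. Let $C$ be the surgery of $F\times\mathbb A^m$ along $S'$ with fibre $F$, and along $S$ with fibre $F^-$. Then $C\to F$ has a section. Put $x'=x\wedge S'_+\wedge\mathbb T^d$. By (5.2),
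$$\widetilde C\simeq x\oplus x'\oplus\big(x\wedge S_+\wedge\mathbb T^{d+j}[-1]\big).$$
Apply the map $(a,b)$ of Proposition 11 to the last summand. We obtain
$$\epsilon:\widetilde C\to x\oplus x'\oplus\big(x\wedge\mathbb T^{d+j}[-1]\big)\oplus\big(x'\wedge\mathbb T^j[-1]\big)\simeq(x\wedge Q_{d+j\,+})\oplus(x'\wedge Q_{j+}).$$
Since $q'$ is invertible on the realizations of $x$, both realizations of $\epsilon$ are isomorphisms with integral coefficients. The same holds for $\chi(G)\epsilon$, because $\chi(G)$ realizes to $p$.

We have $x'\simeq\widetilde{X_2}$, where $X_2$ is the surgery of $\mathbb A^d$ along $S'$ with fibre $F$. Proposition 10 thus applies with $H=\mu=G$ and $X_1=F$. It gives a $G$-variety $\Phi$ whose fixed locus is an iterated vector bundle over $C$. By (B), $\widetilde\Phi=0$.

The variety $\Sigma^V\Phi$ has a rational point, and as a pointed space it is zero in $\mathrm{SH}$. By (A) and (5.3), the $G$-variety $P=\Sigma^{V^i}\Phi$ is $\mathbb A^1$-contractible for large $i$. Its fixed locus is an iterated vector bundle over $\Phi^G$. So $P^G$ maps to $F$, and this map has a section. ∎

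We can now answer Serre's question.

**Theorem 14.** *Let $p$ and $\ell$ be primes with $p\nmid\ell-1$. For some $n$, there is an automorphism of order $p$ of $\mathbb A^n_{\mathbb Q}$ with no fixed point in $\mathbb Q_\ell^{\,n}$. In particular, taking $\ell=2$, for every prime $p$ some affine space over $\mathbb Q$ has an automorphism of order $p$ without rational fixed points.*

*Proof.* Let $\Xi,\Xi'$ be as in **9**. Let $P$ be given by Proposition 13 for $\Xi_0=\Xi\sqcup\Xi'$, and use it to define the classes $\{M\}$ and the group $\mathcal F$. Let $D=\dim P$ and $o\in P(\mathbb Q)$.

For a large multiple $j$ of $\nu$, let $P^-$ be the surgery of $\mathbb A^{D+j}$ along $o\to P$. By rules (b) and (c) and Proposition 8(i),
$$[\Xi'\times P^-\to\Xi']=-\mathbb L^{-j}\{\Xi'\}.$$
Choose $m\ge1$ such that $\nu$ divides $d=D+m$, and embed $\Xi\sqcup\Xi'$ in $P^G\times\mathbb A^m$. Let $C$ be the equivariant surgery of $P\times\mathbb A^m$ along $\Xi$ with fibre $P$, and along $\Xi'$ with fibre $P^-$. Here $G$ acts trivially on $\mathbb A^m$ and on both fibres. Since $C^G$ maps to $P^G$, it has no $\mathbb Q_\ell$-point. By rules (b) and (d),
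$$[C\to\mathrm{pt}]=\{\mathrm{pt}\}+\mathbb L^{-d}\{\Xi\}-\mathbb L^{-d-j}\{\Xi'\}.$$

The group $G$ acts freely on $Q_\nu\subset V\oplus V^*$. Proposition 8(iii) gives
$$\{Q_\nu\times\Xi\}=\mathbb L^{\nu-1}(\mathbb L^\nu-1)\{\Xi\},$$
and likewise for $\Xi'$. So modulo $\mathcal F$ we may drop the powers of $\mathbb L$ in the formula for $[C\to\mathrm{pt}]$. By (9.1), we conclude that $[C\to\mathrm{pt}]\in\mathcal F$.

By Proposition 8(i), every element of $\mathcal F$ is a sum of $\mathbb L$-shifts of classes of arrows
$$\Omega\times P\to\Omega\qquad\text{and}\qquad\Omega\times o\to\Omega\times P,$$
where $\Omega$ is connected and has a free $G$-action. Let $G$ act on these arrows through $\Omega$ only. Apply this to $-[C\to\mathrm{pt}]$, multiply by a large power $\mathbb L^a$, and use rule (a). We obtain a negligible sum
$$s=(C\times\mathbb A^a\to\mathbb A^a)+\sum_i(C_i\to Z_i)$$
of equivariant arrows, where $G$ acts freely on each $Z_i$.

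Because the action is free, the algebra $\mathcal O(\bigsqcup Z_i)$ is generated by its nontrivial isotypic part. Hence $\bigsqcup Z_i$ has an equivariant closed embedding in some $V^c$, and its image misses the origin. Consider
$$A=\mathbb A^a\times V^c,\qquad A^G=\mathbb A^a\times0.$$
It contains the targets of the arrows of $s$ as disjoint closed invariant subvarieties, the first target being $A^G$.

Let $X$ be the equivariant surgery of $A$ along these arrows. Its fixed locus lies over $A^G$, so it maps to $C^G$ and has no $\mathbb Q_\ell$-point. Since $s$ is negligible, we have $X\sim\mathrm{pt}$ once $c$ is large enough. Thus $X\times\mathbb A^e\cong\mathbb A^n_{\mathbb Q}$ for some $e$ and $n$. Let $G$ act trivially on $\mathbb A^e$. A generator of $G$ is the required automorphism. ∎

**Corollary 15.** *For a finite group $\Gamma$ and a prime $\ell$, the following are equivalent.*

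(1) *The order of $\Gamma$ is prime to $\ell-1$.*

(2) *$\Gamma$ acts on some $\mathbb A^n_{\mathbb Q}$ so that the action on $\mathbb Q_\ell^{\,n}$ is free.*

(3) *$\Gamma$ acts on some $\mathbb A^n_{\mathbb Q_\ell}$ so that the action on $\mathbb Q_\ell^{\,n}$ is free.*

*In particular, every finite group acts on some $\mathbb A^n_{\mathbb Q}$ so that the action on $\mathbb Q^n$ is free.*

*Proof.* (1) ⇒ (2). For each subgroup $G\subset\Gamma$ of prime order, let $X_G$ be the affine space given by Theorem 14. The variety of $G$-equivariant maps $\Gamma\to X_G$ is an affine space with an action of $\Gamma$, and it maps $G$-equivariantly to $X_G$. On the product of these spaces, no element of prime order fixes a $\mathbb Q_\ell$-point.

The implication (2) ⇒ (3) is clear, and (3) ⇒ (1) follows from Theorem 2(ii). For the last statement take $\ell=2$. ∎

**Remark 16.** The proof gives no explicit bound on $n$, because it uses (A). In particular it does not decide the case of an involution of $\mathbb A^3_{\mathbb Q}$, which Serre singles out. By Theorem 2(i) the least dimension of a counterexample is at least $3$, and it would be interesting to determine it.
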